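\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\advance\textwidth1in \advance\oddsidemargin-.5in \advance\evensidemargin-.5in
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\renewcommand\labelenumi{\textup{(\roman{enumi})}}

\newcommand\Prb{\operatorname{\mathbb P}}
\newcommand\E{\operatorname{\mathbb E}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\supp{\operatorname{supp}}
\newcommand\R{\mathbb R}
\newcommand\N{\mathbb N}
\newcommand\F{\mathbb F_2}
\newcommand\cG{\mathcal G}
\newcommand\cK{\mathcal K}
\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
\newcommand\cU{\mathcal U}
\newcommand\cell[1]{\langle#1\rangle}
\newcommand\cl{\sqsubseteq}
\renewcommand\le{\leqslant}
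\renewcommand\ge{\geqslant}

\title{Consistent random orderings of $\omega$-categorical structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60G09, 03C35, 05D10, 37B05}

\begin{document}

\begin{abstract}
A random ordering of a structure is consistent if isomorphic finite
substructures are ordered with the same distribution. We construct a
homogeneous $\omega$-categorical structure that has an amenable automorphism
group and the ordering property, and yet has a non-uniform consistent random
ordering. Thus an amenable oligomorphic group need not be uniquely ergodic. The
method, a Hrushovski construction on infinitely many scales, also gives graphs
of arbitrarily large girth and infinite chromatic number with
$\omega$-categorical Ramsey expansions.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a countably infinite relational structure, and let $\cO_M$ be the
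compact space of total orderings of its points. Recall that $M$ is
\emph{homogeneous} if every isomorphism between finite substructures extends to
an automorphism. It is \emph{$\omega$-categorical} if $\Aut(M)$ is
\emph{oligomorphic}, i.e., has finitely many orbits on $M^k$ for every~$k$.

A random ordering of $M$ is \emph{consistent} if
\[
 \Prb(x_1<\dots<x_k)=\Prb(y_1<\dots<y_k)
\]
whenever $x_i\mapsto y_i$ is an isomorphism of substructures. For homogeneous
$M$ this says that its distribution is an $\Aut(M)$-invariant measure
on~$\cO_M$.

\begin{example}\label{x:cliques}
Ordering the points by i.i.d.\ $U(0,1)$ random variables gives the
\emph{uniform} random ordering, which is always consistent. If $M$ is a disjoint
union of infinitely many infinite cliques, we get another consistent ordering by
ordering the cliques at random and then each clique at random; see~\cite{BBJ}.
\end{example}

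The second ordering in Example~\ref{x:cliques} is non-uniform for a
deterministic reason: some ordered pattern is avoided altogether. We say that
$M$ has the \emph{ordering property} if this cannot happen, i.e., if every
ordering of $M$ contains a copy of every ordering of every finite substructure.
For homogeneous $M$ this means that the flow $\cO_M$ is minimal. (A \emph{flow}
is a continuous action on a non-empty compact space, and it is \emph{minimal} if
all orbits are dense.) A topological group is \emph{amenable} if every flow has
an invariant probability measure, \emph{extremely amenable} if every flow has a
fixed point, and \emph{uniquely ergodic} if every minimal flow has exactly one
invariant probability measure.

Angel, Kechris and Lyons~\cite{AKL} proved that many classes of graphs,
hypergraphs and metric spaces have only the uniform consistent ordering, and
deduced that the corresponding automorphism groups are uniquely ergodic.
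Balister, Bollob\'as and Janson~\cite{BBJ} proved uniformity for a wide range of
hereditary graph properties, including the graphs of girth at least~$g$. Jahel
and Tsankov~\cite{JT} then found a general explanation for many such results. If
$M$ is transitive and $\omega$-categorical, has no algebraicity and weakly
eliminates imaginaries, then either $M$ has an invariant ordering or the uniform
measure is the only invariant measure on~$\cO_M$. Their proof rests on a strong
independence property of all invariant measures of oligomorphic groups. That
property excludes the Gaussian constructions which give non-uniform orderings of
Euclidean metric spaces in~\cite{AKL}.

One might therefore expect that, for $\omega$-categorical structures, avoided
patterns are the only source of non-uniformity, and more generally that amenable
oligomorphic groups are uniquely ergodic. Our main result, proved in
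Section~\ref{s:labels}, shows that both expectations are false.

\begin{theorem}\label{t:main}
 There is a homogeneous $\omega$-categorical structure\/ $M$ such that
 \begin{enumerate}
  \item $\Aut(M)$ is amenable and transitive;
  \item $M$ has the ordering property;
  \item $M$ has a consistent random ordering that is not uniform.
 \end{enumerate}
\end{theorem}

\begin{corollary}
 There is a closed oligomorphic permutation group that is amenable but not
 uniquely ergodic.
\end{corollary}

\begin{remark}
Angel, Kechris and Lyons asked whether every amenable Polish group with
\emph{metrizable} universal minimal flow is uniquely ergodic. For oligomorphic
groups, metrizability does not follow from amenability~\cite{BHJN}, and we do
not know whether it holds in our example. So Theorem~\ref{t:main} does not decide
their question for oligomorphic groups. It does show that a positive answer would
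have to use metrizability, even to treat the single minimal flow~$\cO_M$.
\end{remark}

The structure $M$ carries a triple system which on a small scale looks like one
of Hrushovski's $\omega$-categorical constructions~\cite{Hr}. Those are sparse,
and Evans, Hubi\v cka and Ne\v set\v ril~\cite{EHN} showed that a sparse graph
with infinite degrees has no $\omega$-categorical expansion with amenable
automorphism group. Sparse graphs also have finite chromatic number;
cf.~\cite{KNT}. We shall therefore insert infinitely many dense finite
configurations, on larger and larger scales, while keeping the number of orbits
on $k$-tuples finite. The simplest use of this method, given in
Section~\ref{s:glue}, is the following.

\begin{theorem}\label{t:girth}
 For every\/ $g\ge3$ there is a homogeneous $\omega$-categorical structure\/ $M$
 that carries an invariant graph of girth greater than\/ $g$ and infinite
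 chromatic number, and such that\/ $\cO_M$ is the universal minimal flow of\/
 $\Aut(M)$. Moreover, for a suitable ordering, $(M,<)$ is $\omega$-categorical
 and has an extremely amenable automorphism group.
\end{theorem}

Section~\ref{s:random} describes the random ordering, and Sections
\ref{s:complexes} and~\ref{s:glue} develop the construction. The dense
configurations come from an auxiliary Ramsey theorem, of the same kind as the
girth Ramsey theorem of Reiher and R\"odl~\cite{RR} but for colourings of
substructures. We prove it in the Appendix.

\section{Some non-uniform orderings of triple systems}\label{s:random}

A \emph{labelled triple system} $M$ consists of a countable set of points, a
family of 3-sets of points called \emph{lines}, and, for each line, a set of two
\emph{labels}. Isomorphisms may rename the labels. Given a set $\xi$ of labels,
call a line \emph{active} if exactly one of its labels lies in~$\xi$. Let
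$W_\xi(M)$ be the vector space over $\F$ generated by the points, subject to
$a+b+c=0$ for each active line $\{a,b,c\}$.

Now put each label into $\xi$ independently with probability~$\frac12$. Given
$\xi$, let $\phi_1,\phi_2,\dots$ be independent Haar-distributed linear
functionals on $W_\xi(M)$, and order the points by the values
\begin{equation}\label{e:X}
 X_x=\sum_{i\ge1}\phi_i(x)2^{-i}\in[0,1].
\end{equation}
Linear relations are used in a similar way in \cite{AKL} and~\cite{BBJ}; here
they are switched on and off by the labels.

\begin{lemma}\label{l:random}
 Suppose that, for every\/ $\xi$, distinct points have distinct images in\/
 $W_\xi(M)$. Then \eqref{e:X} defines a random ordering whose distribution is
 invariant under all automorphisms. Suppose further that\/ $\{a,b,c\}$ is a line
 and\/ $x$ a fourth point, and that for every\/ $\xi$ these four points satisfy
 no linear relation in\/ $W_\xi(M)$, apart from\/ $a+b+c=0$ when the line is
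 active. Then
 \[
  \Prb(x<a,b,c)=\tfrac{13}{56}\ne\tfrac14.
 \]
\end{lemma}
\begin{proof}
The values \eqref{e:X} are a.s.\ distinct, and invariance is clear. If the line
is inactive, the four values are i.i.d.\ and the probability is~$\frac14$. If it
is active, $X_x$ is uniform and independent of the other three, so the
probability is $m=\E\min(X_a,X_b,X_c)$. With probability $\frac14$ the three
first digits vanish, and otherwise exactly one of them does. Hence
$m=\frac14\cdot\frac m2+\frac34\cdot\frac14$, so $m=\frac3{14}$. The average of
$\frac14$ and $\frac3{14}$ is~$\frac{13}{56}$.
\end{proof}

\begin{remark}
The labels are needed for the ordering property. On an active line $a<b<c$, the
first non-zero digits of $X_b$ and $X_c$ are in the same place, and that of $X_a$
comes later. So if all lines were active, no two lines $a<b<c$ and $a'<b'<c'$
could satisfy $b<a'<b'<c$. With labels, every choice of $\xi$ leaves room for
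copies of this pattern made of inactive lines.
\end{remark}

\section{Complexes and closed sets}\label{s:complexes}

A \emph{complex} $K$ is a finite family of non-empty finite sets, called
\emph{cells}, which contains $\{x\}$ for each element $x$ of a cell. We identify
$x$ with $\{x\}$ and call it a \emph{point}. Each cell $c$ carries an integer
\emph{weight} $w(c)$ and a positive integer \emph{threshold} $\lambda(c)$, both
preserved by isomorphisms. Write $\cell c$ for the family of cells contained
in~$c$. A \emph{subcomplex} is a subfamily $J$ such that $\cell c\subseteq J$ for
all $c\in J$. For any set $J$ of cells, $|J|$ is the number of cells, and we put
\[
 \delta(J)=\sum_{c\in J}w(c),\qquad d(c)=\delta(\cell c).
\]
Thus $\delta$ is a predimension as in~\cite{Hr}. A dense configuration has very
negative predimension, which we shall cancel by placing a single heavy cell on
top of it. A subcomplex that contains much of the configuration without this cell
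then has a misleading value of~$\delta$. This is the reason for the next
definition.

A subcomplex $J$ is \emph{$t$-thin} in $K$ if
\[
 |J\cap\cell c|\le t\lambda(c)\qquad\text{for all }c\in K\setminus J,
\]
and \emph{thin} if it is 1-thin. The following facts are immediate. The union of
an $s$-thin and a $t$-thin subcomplex is $(s+t)$-thin, and the intersection of
two thin subcomplexes is thin. If $J$ is $t$-thin in $K$ and $R$ is a subcomplex,
then $J\cap R$ is $t$-thin in~$R$. If $J$ is $t$-thin in $R$ and $R$ is thin
in~$K$, then $J$ is $t$-thin in~$K$.

A subcomplex $A$ is \emph{closed} in $K$, written $A\cl K$, if it is thin and
$\delta(S)>\delta(A)$ for every thin $S\supsetneq A$. A \emph{completion} of a
subcomplex $J$ is a thin $S\supseteq J$ with $\delta(S)\le\delta(J)$. If $J$ has
a completion then it has a closed one: take a largest completion among those
minimizing~$\delta$.

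\begin{lemma}\label{l:basic}
 Suppose that every $2$-thin subcomplex of\/ $K$ has a completion, and let\/
 $A\cl K$.
 \begin{enumerate}
  \item $\delta(J\setminus A)>0$ for every thin\/ $J\not\subseteq A$.
  \item $A\cap R\cl R$ for every thin\/~$R$.
  \item If\/ $A'\cl A$ then\/ $A'\cl K$.
 \end{enumerate}
 In particular, an intersection of closed subcomplexes is closed.
\end{lemma}
\begin{proof}
If $S$ is a completion of $A\cup J$, then
$\delta(A\cup J)\ge\delta(S)>\delta(A)$. This gives (i), and (ii) follows. For
(iii), let $J\supsetneq A'$ be thin. Then
\[
 \delta(J)-\delta(A')=\delta(J\setminus A)+\bigl(\delta(J\cap A)-\delta(A')\bigr),
\]
where both terms are non-negative and at least one is positive.
\end{proof}

To \emph{double} a maximal cell $c$ is to add $d(c)$ to its weight. A
\emph{doubling} of $K$ is obtained by doubling some set, possibly empty, of its
maximal cells. This does not affect thinness. Write $\cell c^*$ for $\cell c$
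with $c$ doubled. We call $K$ \emph{tame} if the following hold.
\begin{itemize}
 \item[(T1)] The empty complex and all $\cell c$, $c\in K$, are closed in~$K$.
 \item[(T2)] For each $c\in K$, no proper closed subcomplex of $\cell c$ contains
  all points of~$c$. Furthermore, if $Y\cl\cell c^*$ and $J$ is 3-thin in
  $\cell c$, then $Y\cup J$ has a completion in~$\cell c^*$.
 \item[(T3)] If $R$ is thin in $K$, then every 2-thin subcomplex of $R$ has a
  completion in every doubling of~$R$.
\end{itemize}
In a tame complex, $\delta$ is positive on non-empty thin subcomplexes. In
particular $d(c)>0$, so a completion in $\cell c^*$ is also one in~$\cell c$.
Thin subcomplexes of tame complexes are tame. By (T2) and
Lemma~\ref{l:basic}(ii), a closed subcomplex contains each cell whose points it
contains.

The key fact is that a tame complex can be taken apart one cell at a time.

\begin{lemma}\label{l:peel}
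 Let\/ $K$ be tame, $A\cl K$ and\/ $A\ne K$. Then there are a maximal cell\/ $c$
 and a thin subcomplex\/ $K^-\supseteq A$ such that
 \[
  c\notin K^-,\qquad K=K^-\cup\cell c,\qquad K^-\cap\cell c\cl\cell c^*.
 \]
\end{lemma}
\begin{proof}
Let $c_1,\dots,c_m$ be the maximal cells of $K$ outside~$A$. Double them all, to
get a complex $K'$ with predimension~$\delta'$. For a set $X$ of cells, let
\[
 \rho(X)=\min\{\delta'(S)-\delta(A):S\text{ thin},\ S\supseteq A\cup X\}.
\]
Then $\rho$ is increasing and $\rho(\emptyset)=0$. It is also submodular, since
the intersection of two thin subcomplexes is thin and their union has a
completion in~$K'$.

Let $X_i$ be the set of cells of $\cell{c_i}$ that lie in some other
$\cell{c_j}$. Completing $A\cup\cell{c_i}$ shows that
\[
 \rho(X_i)\le2d(c_i)-\delta(A\cap\cell{c_i})\le2d(c_i).
\]
We now argue as in Shearer's inequality. List the cells of $X=\bigcup_iX_i$, and
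write $\rho(X)$ as the sum of their successive non-negative increments. By
submodularity, the increments of the cells in $X_i$ sum to at most $\rho(X_i)$.
As every cell of $X$ lies in at least two of the~$X_i$,
\[
 \rho(X)\le\frac12\sum_i\rho(X_i)\le\sum_id(c_i)<\delta'(K)-\delta(A).
\]
Let $S$ be a largest subcomplex attaining $\rho(X)$. Then $S\cl K'$ and $S\ne K$,
so some $c=c_i$ is not in~$S$. By Lemma~\ref{l:basic}(ii), $Y=S\cap\cell c$ is
closed in $\cell c^*$. Put $K^-=A\cup Y\cup\bigcup_{j\ne i}\cell{c_j}$. Then
$K^-\cap\cell c=Y$. Every cell outside $K^-$ lies in $\cell c$, where $Y$ is
thin, so $K^-$ is thin.
\end{proof}

\begin{lemma}\label{l:alternate}
 Let\/ $K=K_1\cup K_2$, where each\/ $K_i$ is thin in\/ $K$ and every $2$-thin
 subcomplex of\/ $K_i$ has a completion in\/~$K_i$. If\/ $J\cap K_1$ is thin and\/
 $J\cap K_2$ has a completion in\/ $K_2$, then the subcomplex\/ $J$ has a
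 completion in\/~$K$.
\end{lemma}
\begin{proof}
Let $S$ be a completion of $J\cap K_2$ and put $J'=J\cup S$. Then
$\delta(J')\le\delta(J)$, $J'\cap K_2=S$ is thin, and $J'\cap K_1$ is 2-thin. So
$J'$ satisfies the hypothesis with $K_1$ and $K_2$ interchanged. Repeat until
nothing is added. Both traces are then thin, and hence so is their union.
\end{proof}

Gluing two complexes will cost one unit of thinness. The next lemma recovers it.

\begin{lemma}\label{l:three}
 Let\/ $K$ be tame, $A\cl K$, and let\/ $J$ be $3$-thin. Then\/ $A\cup J$ has a
 completion in every doubling\/ $K'$ of\/~$K$.
\end{lemma}
\begin{proof}
We use induction on $|K|$, and may assume $A\ne K$. Take $c$ and $K^-$ from
Lemma~\ref{l:peel}, and put $Y=K^-\cap\cell c$. Then $K^-$ is tame, $A\cl K^-$,
and $K'$ restricts to doublings of $K^-$ and of~$\cell c$. By induction,
$A\cup(J\cap K^-)$ has a closed completion $S$ in this doubling of~$K^-$. It is
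enough to complete $S\cup J$ in~$K'$.

No cell of $Y$ is doubled, so Lemma~\ref{l:basic} gives $S\cap Y\cl Y$ and then
$S\cap Y\cl\cell c^*$. By (T2), the trace
$(S\cup J)\cap\cell c=(S\cap Y)\cup(J\cap\cell c)$ has a completion, whether or
not $c$ is doubled. The trace on $K^-$ is $S$, which is thin. Now apply
Lemma~\ref{l:alternate}.
\end{proof}

\section{Gluing complexes}\label{s:glue}

Suppose that $K_1$ and $K_2$ have a common closed subcomplex $A$ and no other
common points. We call $K_1\cup K_2$ their \emph{free amalgam} over~$A$.

\begin{lemma}\label{l:amalgam}
 A free amalgam\/ $K$ of tame complexes\/ $K_1$, $K_2$ is tame, and\/
 $K_i\cl K$.
\end{lemma}
\begin{proof}
A cell whose points all lie in $A$ belongs to $A$, so each $K_i$ is a subcomplex
of~$K$. Thus (T2) is inherited. As $A$ is thin in $K_2$, $K_1$ is thin in~$K$. If
$S\supsetneq K_1$ is thin, then
$\delta(S)-\delta(K_1)=\delta(S\cap K_2)-\delta(A)>0$. So $K_1\cl K$, and
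likewise $K_2\cl K$.

For (T3), let $R$ be thin, fix a doubling of $R$, and let $J$ be 2-thin in~$R$.
The complexes $R_i=R\cap K_i$ are tame, and the doubling restricts to a doubling
of each. Enlarge $J$ by a completion of $J\cap R_1$. Its trace on $R_1$ is now
thin. Its trace on $R_2$ is 3-thin, so has a completion by Lemma~\ref{l:three}
with $A=\emptyset$. Hence Lemma~\ref{l:alternate} applies. Finally, (T1) follows
from Lemma~\ref{l:basic}(iii).
\end{proof}

We next describe the dense configurations. In what follows a finite
\emph{structure} may have partial functions, of positive arity, as well as
relations; a substructure is a subset closed under the functions. A \emph{piece}
of a structure is a substructure, and a piece of a tame complex is a closed
subcomplex.

For $P$ of either kind, a \emph{$P$-system} is a finite family of copies of
pieces of~$P$, called \emph{bags}, such that the common elements of any two bags
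form a piece of each, on which they agree. A \emph{forest} in the system is a
union of bags $F=B_1\cup\dots\cup B_m$ such that
\begin{itemize}
 \item for each $i>1$, $B_i\cap(B_1\cup\dots\cup B_{i-1})\subseteq B_j$ for some
  $j<i$;
 \item for each bag $B$, $B\cap F\subseteq B_i$ for some~$i$.
\end{itemize}

\begin{theorem}\label{t:ramsey}
 Let\/ $P$ be a finite ordered structure and\/ $r,N\ge1$. There is a $P$-system
 on an ordered set\/ $Z$, whose order extends those of the bags, such that
 \begin{enumerate}
  \item any\/ $N$ elements of\/ $Z$ lie in a forest;
  \item for every $r$-colouring of the subsets of\/ $Z$, there is a bag
   isomorphic to\/ $P$ in which isomorphic substructures have the same colour.
 \end{enumerate}
\end{theorem}

This is proved in the Appendix. If $P$ is non-empty we can make $Z$ as large as
we like by taking disjoint copies.

\begin{lemma}\label{l:cell}
 Let\/ $P$ be a non-empty tame complex, let\/ $d>\delta(P)$ be an integer, and
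 put\/ $\lambda=2d|P|$. Let\/ $L$ be the union of a $P$-system with more than\/
 $\lambda$ points, in which any\/ $4\lambda$ points lie in a forest. Form\/
 $K=\cell c$ by adding to\/ $L$ the set\/ $c$ of all its points, with weight\/
 $d-\delta(L)$ and threshold\/~$\lambda$.

 Then\/ $K$ is tame and every bag is closed in\/~$K$. If\/ $Y\ne K$ is closed
 in\/ $K$ or in\/ $\cell c^*$, then\/ $Y$ has at most\/ $\lambda$ points and is
 closed in every forest containing it.
\end{lemma}
\begin{proof}
A forest $F=B_1\cup\dots\cup B_m$ is an iterated free amalgam, so it is tame. For
each bag $B$ we have $B\cap F=B\cap B_i$ for some $i$, and this is closed in both
$B$ and~$F$. So $F$ is thin in $L$ and contains every cell of $L$ whose points it
contains. In particular, every 4-thin subcomplex of $K$, other than $K$, lies in a
forest, since it has at most $4\lambda$ cells.

Let $S$ be thin in~$F$. Split $S$ into the parts
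$S\cap B_i\setminus(B_1\cup\dots\cup B_{i-1})$. By Lemma~\ref{l:basic}(i) in
$B_i$, each non-empty part has weight at least~1. Hence $|S|\le|P|\delta(S)$, and
\begin{equation}\label{e:small}
 S\text{ thin in }F\text{ and }\delta(S)\le2d
 \quad\Longrightarrow\quad S\text{ thin in }K.
\end{equation}
If $Y$ is as in the statement then $\delta(Y)<2d$, so the last assertion follows
from~\eqref{e:small}.

Let $B$ be a bag or empty. It is thin in $K$, as $|B|\le\lambda$ and $B$ meets
each bag in a closed subcomplex. Let $S\supsetneq B$ be thin. If $S=K$ then
$\delta(S)=d>\delta(B)$. Otherwise $S$ lies in a forest, in which $B$ is closed,
and again $\delta(S)>\delta(B)$. Thus $B\cl K$.

We need to check (T2) only for~$c$. The first part holds because $c$ has more
than $\lambda$ points. For the second we may assume $Y,J\ne K$, so that $Y\cup J$
lies in a forest~$F$. As $Y\cl F$, Lemma~\ref{l:three} gives a completion $S$ of
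$Y\cup J$ in~$F$. If $\delta(S)\le2d$ then $S$ is a completion in $\cell c^*$
by~\eqref{e:small}, and otherwise $K$ itself is one.

For $R=K$, (T3) follows from (T2) with $Y=\emptyset$. Any other thin $R$ is thin
in a forest, and so is tame. Finally, each $\cell{c'}$ with $c'\ne c$ is closed in
a bag, so (T1) follows from Lemma~\ref{l:basic}(iii).
\end{proof}

We now pass to the limit. We allow some 3-element cells to be labelled lines, as
in Section~\ref{s:random}. In a free amalgam the labellings must agree on $A$, but
other labels may coincide or not. An \emph{embedding} is an isomorphism onto a
closed subcomplex; it includes an injective map on the labels in use.

Let $C_0,C_1,\dots$ be a finite or infinite sequence of tame complexes, each of
the form $\cell c$, with $C_0$ a single point. Let $\cK_n$ be the class generated
from $\emptyset,C_0,\dots,C_n$ by isomorphisms and free amalgams, and let
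$\cK=\bigcup_n\cK_n$. Call the sequence a \emph{tower} if, for each $n\ge1$,
$\delta(C_n)\ge n$ and all proper closed subcomplexes of $C_n$ lie
in~$\cK_{n-1}$.

\begin{lemma}\label{l:limit}
 For any tower the following hold.
 \begin{enumerate}
  \item Each\/ $\cK_n$ is closed under taking closed subcomplexes, and each\/
   $\cell c$ in a member of\/ $\cK_n$ is a copy of one of\/ $C_0,\dots,C_n$.
  \item For each\/ $k$, $\cK$ has only finitely many members with\/ $\delta\le k$,
   up to isomorphism.
  \item There is a union\/ $M$ of a chain\/ $K_1\cl K_2\cl\cdots$ in\/ $\cK$ such
   that every member of\/ $\cK$ embeds in\/ $M$, and every isomorphism between
   finite closed subcomplexes extends to an automorphism. The automorphism
   group\/ $G$ is transitive and oligomorphic on the points.
 \end{enumerate}
\end{lemma}
\begin{proof}
A closed subcomplex of a free amalgam is the free amalgam of its two traces, which
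are closed. So the first part of (i) follows by induction. Every member other than
$\emptyset$ and the copies of the $C_i$ is a free amalgam of two proper closed
subcomplexes. This gives the second part of~(i). It also gives (ii), by induction
on~$k$, since proper closed subcomplexes have smaller $\delta$ and two complexes
have only finitely many free amalgams.

The existence of $M$ is Fra\"\i ss\'e's theorem for a class with distinguished
embeddings; see e.g.~\cite{EHN}. (Closed in $M$ means closed in some~$K_i$.)
Points are closed, so $G$ is transitive. Adding one point at a time and taking
closed completions, we see that any $k$ points lie in a closed subcomplex with
$\delta\le k\delta(C_0)$. By (ii), $G$ has finitely many orbits on $k$-tuples.
\end{proof}

We also regard $M$ as a relational structure on its points, with one relation for
each $G$-orbit of tuples. This structure is homogeneous and $\omega$-categorical,
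and $G$ has dense image in its automorphism group. So amenability, minimality and
invariance may all be checked for~$G$.

\begin{proof}[Proof of Theorem~\ref{t:girth}]
Let $C_0$ be a point of weight $g$ and threshold~1. Let $C_1$ consist of two points
and an \emph{edge} joining them, of weight $1-g$ and threshold~2. All subcomplexes
of these are thin, and both are tame.

Suppose $\cK_n$ is defined, $B\in\cK_n$ is non-empty and ordered, and $r\ge1$. Make
the points of $B$ into an ordered structure, with relations recording the cells,
and with partial functions giving the $j$th point of the least closed subcomplex
containing a tuple. Its substructures are exactly the closed subcomplexes. Choose
$d>\max(\delta(B),n)$, apply Theorem~\ref{t:ramsey} with $N=8d|B|$, and let
$C_{n+1}$ be given by Lemma~\ref{l:cell}. Forests lie in $\cK_n$, so this extends
the tower. Continue so that every pair $(B,r)$ is treated at some stage, and let
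$M$ be the limit.

By construction, the class of all ordered members of $\cK$ has the Ramsey property
for closed subcomplexes. Its limit $(M,<)$ is $\omega$-categorical. By the theorem
of Kechris, Pestov and Todorcevic~\cite{KPT} (see \cite{EHN} for distinguished
embeddings), $\Aut(M,<)$ is extremely amenable, and $\cO_M$ is the universal minimal
flow provided that the ordering property holds.

The usual argument gives this property. Let $B$ have points $x_1,\dots,x_k$. Add
isolated points $z_i$, put $x_1<z_1<x_2<\dots<x_k$, and take the disjoint union with
a reversed copy. Given a second ordering of $M$, colour each closed pair of isolated
points according to whether the two orderings agree on it. In a monochromatic copy,
one of the two copies of $B$ is increasing in the second ordering.

The Ramsey property for points, with $B=C_1$, shows that the graph of edges has
infinite chromatic number. A cycle of length $\ell\le g$ would be a thin subcomplex,
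as all later thresholds exceed~$2g$. It would have $\delta=\ell\le g$, which is
impossible because points are closed.
\end{proof}

\section{A tower of triple systems}\label{s:labels}

Let $C_0$ be a point of weight 2 and threshold~1. Let $C_1$ consist of three points
and a labelled line, of weight $-3$ and threshold~3. Again all subcomplexes are thin
and both complexes are tame. The proper closed subcomplexes of $C_1$ have at most one
point. After doubling the line, they have at most two.

The points and lines of a complex $K$ define the spaces $W_\xi(K)$. Call $\cell c$
\emph{faithful} if $W_\xi(Y)\to W_\xi(\cell c)$ is injective for every $\xi$ and every
$Y\cl\cell c^*$. Thus $C_0$ and $C_1$ are faithful.

\begin{lemma}\label{l:linear}
 Let\/ $C_0,\dots,C_n$ be a tower of faithful complexes. Let\/ $K\in\cK_n$ and\/
 $A,A'\cl K$. Then, for every\/~$\xi$,
 \begin{enumerate}
  \item the map\/ $W_\xi(A)\to W_\xi(K)$ is injective;
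  \item $W_\xi(A)\cap W_\xi(A')=W_\xi(A\cap A')$ in\/ $W_\xi(K)$.
 \end{enumerate}
\end{lemma}
\begin{proof}
We omit $\xi$ from the notation.

(i): We prove this for all tame $K$ in which every $\cell c$ is faithful, by
induction on~$|K|$. If $A\ne K$, apply Lemma~\ref{l:peel} and put
$Y=K^-\cap\cell c$. Comparing generators and relations, $W(K)$ is the pushout of
$W(K^-)$ and $W(\cell c)$ over $W(Y)$. As $W(Y)\to W(\cell c)$ is injective, so is
$W(K^-)\to W(K)$. Now apply the induction hypothesis to $A\cl K^-$.

(ii): Take copies $K^1,\dots,K^m$ of $K$, with the same labels. Glue $K^j$ to
$K^{j+1}$ along $A$ for odd $j$ and along $A'$ for even~$j$, to get $D\in\cK_n$. The
cells of $A_0=A\cap A'$ lie in all copies, and every other cell lies in at most two.
A vector $v\in W(A)\cap W(A')$ has the same image in $W(D)$ from every copy.

Let $S$ be a closed completion of $K^1\cup K^m$. Then $\delta(S)\le2\delta(K)$, so
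$|S|$ is bounded independently of $m$ by Lemma~\ref{l:limit}(ii). For large $m$ there
is thus some $1<j<m$ with $S\cap K^j=A_0$. Then $S=S_1\cup S_2$, where
$S_1\supseteq K^1$, $S_2\supseteq K^m$ and $S_1\cap S_2=A_0$. So $W(S)$ is the pushout
of $W(S_1)$ and $W(S_2)$ over $W(A_0)$. By (i), the copies of $v$ in $K^1$ and $K^m$
are equal in $W(S)$. They therefore come from $W(A_0)$, and by (i) again
$v\in W(A_0)$.
\end{proof}

Let $\Sigma$ be a finite set of labels and $V$ a finite vector space over~$\F$. A
\emph{representation} $\theta$ of $B\in\cK_n$ in $(\Sigma,V)$ consists of an injection
$\iota$ from the labels of $B$ to $\Sigma$ and, for each $\xi\subseteq\Sigma$, an
injective linear map
\[
 f_\xi\colon W_{\iota^{-1}(\xi)}(B)\to V.
\]
No relation is required between the maps for different~$\xi$. If $e\colon A\to B$ is
an embedding, then Lemma~\ref{l:linear}(i) gives a representation $\theta e$ of~$A$.
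The next lemma reduces colourings of embeddings to colourings of representations.

\begin{lemma}\label{l:transfer}
 Let\/ $C_0,\dots,C_n$ be a tower of faithful complexes, let\/ $A,B\in\cK_n$, and
 let\/ $r\ge1$. Suppose that\/ $B$ is non-empty and has a representation in\/
 $(\Sigma,V)$. Then the tower can be extended by a faithful complex\/ $C$ with the
 following property. For every $r$-colouring of the embeddings\/ $A\to C$ there are an
 $r$-colouring\/ $\chi$ of the representations of\/ $A$ and, for each representation\/
 $\theta$ of\/ $B$, an embedding\/ $\tilde\theta\colon B\to C$, such that
 \begin{equation}\label{e:transfer}
  \tilde\theta e\text{ has colour }\chi(\theta e)
  \qquad\text{for every embedding }e\colon A\to B.
 \end{equation}
\end{lemma}
\begin{proof}
We first attach a structure $B_\theta$ to each representation~$\theta$. Rename the
labels of $B$ by~$\iota$. The elements of $B_\theta$ are the points of $B$, together
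with the pairs $(\xi,\phi)$ such that $\xi\subseteq\Sigma$, $\phi\in V^*$ and
$\phi f_\xi\ne0$. For $v\in W_\xi(B)$, let
\[
 \sigma_\xi(v)=\{(\xi,\phi):\phi(f_\xi v)=1\}.
\]
Then $\sigma_\xi$ is an injective linear map, sets being added by symmetric
difference. Call $S\subseteq B_\theta$ \emph{saturated} if its points are those of a
closed subcomplex $S_0$ and, for all $\xi$ and~$v$,
\begin{equation}\label{e:saturated}
 \sigma_\xi(v)\subseteq S\iff v\in W_\xi(S_0).
\end{equation}
By Lemma~\ref{l:linear}(ii), intersections of saturated sets are saturated. For any
embedding $e\colon A'\to B$, the natural copy of $A'_{\theta e}$ in $B_\theta$ is
saturated, since a subspace of $V$ is the intersection of the hyperplanes containing
it. Its subsets are saturated in $A'_{\theta e}$ if and only if they are saturated
in~$B_\theta$.

The \emph{name} of a point $x$ is $(f_\xi x)_{\xi\subseteq\Sigma}$, and the name of a
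pair is the pair itself. Distinct elements have distinct names, as no line is active
for $\xi=\emptyset$. Order $B_\theta$ by a fixed ordering of the names, and give it
relations recording the names, the cells and the labels. Also give it partial
functions, one for each name and arity, which return the element of that name in the
least saturated set containing their arguments. (Only boundedly many arities are
needed.) The substructures are then exactly the saturated sets, and each
$A_{\theta e}$ embeds in $B_\theta$ as a structure.

Let $P$ be the disjoint union of the $B_\theta$, ordered one after another, and let
$P_0\in\cK_n$ be the complex on its points. Choose $d>\max(\delta(P_0),n)$. Apply
Theorem~\ref{t:ramsey} to $P$ with $N=8d|P_0|$ and $(r+1)^s$ colours, where $s$ is the
number of representations of~$A$. The points in the resulting set $Z$ carry a
$P_0$-system, with union $L$ say. Let $C=\cell c$ be given by Lemma~\ref{l:cell}. This
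extends the tower.

Suppose the embeddings $A\to C$ are coloured. If a substructure $S$ of a bag is
isomorphic to $A_\eta$, for a representation $\eta$ of~$A$, then the isomorphism is
unique. Together with the label map of $\eta$ it gives an embedding $A\to C$. Colour
$S$ by the list, indexed by $\eta$, of the colours of these embeddings, with a blank
when $S\not\cong A_\eta$. Take a bag as in Theorem~\ref{t:ramsey}(ii), and let
$\tilde\theta$ map $B$ onto the points of the copy of $B_\theta$ in this bag. The
colour of $\tilde\theta e$ then depends only on $\theta e$, which
is~\eqref{e:transfer}.

It remains to show that $C$ is faithful. Fix $\xi\subseteq\Sigma$. For a point $x$, the
set $\sigma_\xi(x)$ consists of the elements with names $(\xi,\phi)$ in the substructure
generated by~$x$. So it is the same in every bag containing $x$, and we obtain a linear
map $\sigma_\xi$ from $W_\xi(L)=W_\xi(C)$ to the subsets of~$Z$.

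We claim that the induced map on $W_\xi(F)$ is injective for every forest
$F=B_1\cup\dots\cup B_m$ of the $P$-system. This holds for $m=1$. For $m>1$, put
$F'=B_1\cup\dots\cup B_{m-1}$. Suppose that $\sigma_\xi(v'+v)=0$, where $v'\in W_\xi(F')$
and $v\in W_\xi(B_m)$. Then $\sigma_\xi(v)=\sigma_\xi(v')$ lies in $B_m\cap F'$, which is a
substructure of~$B_m$. By \eqref{e:saturated}, applied in each component of~$P$, $v$
comes from $W_\xi(B_m\cap F')$. So $v'+v$ comes from $W_\xi(F')$, and is zero by induction.

Finally, a proper $Y\cl\cell c^*$ lies in such a forest $F$ and is closed in the complex
on its points. By Lemma~\ref{l:linear}(i) and the claim, $W_\xi(Y)\to W_\xi(C)$ is
injective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Apply Lemma~\ref{l:transfer} repeatedly, so that each of the countably many choices of
$(A,B,\Sigma,V,r)$ is treated at some stage. Let $M$ and $G$ be given by
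Lemma~\ref{l:limit}. As every $C_n$ embeds in $M$, the conclusion of
Lemma~\ref{l:transfer} holds with $M$ in place of~$C$.

\smallskip\noindent(iii):
By Lemma~\ref{l:linear}(i), $W_\xi(A)\to W_\xi(M)$ is injective for every finite
closed~$A$. In particular points are non-zero, and by Lemma~\ref{l:linear}(ii) they are
distinct. The disjoint union of a line and a point embeds in~$M$. So
Lemma~\ref{l:random} gives a consistent random ordering that is not uniform.

\smallskip\noindent(i):
We verify the convex Ramsey property of Moore~\cite{Mo}, and recall why it suffices. Let
$\Omega$ be a $G$-flow and $\omega\in\Omega$. Fix $h_1,\dots,h_k\in G$, a continuous map
$\Phi$ from $\Omega$ to some $\R^m$, and $\varepsilon>0$. There is a finite closed $A$
such that $\Phi(h^{-1}\omega)$ is determined, up to an error $\varepsilon$, by the colour
of $h|_A$ in some finite colouring of the embeddings $A\to M$. Take a finite closed $B$
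containing $A$ and all $h_i^{-1}A$, and take $\Sigma$ and $V$ large.

Let $\theta$ be a random representation of $B$, obtained by choosing $\iota$ uniformly
and then the $f_\xi$ uniformly and independently. The restriction of a uniform injection
is uniform, so the distribution of $\theta e$ does not depend on the embedding
$e\colon A\to B$. Extend $\tilde\theta$ to $h\in G$, and let $\nu$ be the distribution of
$h^{-1}\omega$. As $h_ih^{-1}=(hh_i^{-1})^{-1}$, \eqref{e:transfer} shows that the
integrals of $\Phi$ with respect to $\nu$ and $h_i\nu$ differ by at most~$2\varepsilon$. A
weak$^*$ limit point of such measures $\nu$ is invariant.

\smallskip\noindent(ii):
Let $<$ be any ordering of $M$, and let $B\in\cK$ have points $x_1,\dots,x_k$. We must
embed $B$ so that $x_1<\dots<x_k$. Form $B^+$ by adding isolated points
$z_1,\dots,z_{k+2}$, and let $A$ consist of two isolated points. Every pair of points that
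contains some $z_j$ is a closed copy of $A$ in~$B^+$.

Let $\Sigma$ have twice as many labels as~$B$. Put $q=2k+2$ and $m=2^{q-1}$, and let $V$ be
the space of subsets of $\{1,\dots,n\}$, with $n$ large. Call an $m$-subset a
\emph{block}. Evaluation at all functionals on $\F^q$ embeds any space of dimension at most
$q$ in the subsets of a $2m$-set, so that all non-zero vectors become blocks.

Colour each embedding $A\to M$ by the order of its two points, and take $\chi$ and the
embeddings $\tilde\theta\colon B^+\to M$ as in~\eqref{e:transfer}. By the product Ramsey
theorem, if $n$ is large enough, there are sets $I_\xi\subseteq\{1,\dots,n\}$ of size $2mq$
with the following property. Suppose a representation of $A$ sends its two points, for each
$\xi$, to blocks in $I_\xi$ of which one lies entirely below the other. Then its colour
depends only on the set $S\subseteq2^\Sigma$ of those $\xi$ for which the first point has the
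lower block. Let $\cU$ be the family of those $S$ that have the same colour as~$2^\Sigma$.

We now follow the proof of Arrow's theorem. A representation of $B^+$ can send
$z_1,z_2,z_3$ to successive blocks of $I_\xi$ in any order, chosen separately for
each~$\xi$. Their images in $M$ are totally ordered. Hence exactly one of $S$ and its
complement $S^c$ lies in $\cU$. Also, three sets covering every $\xi$ once or twice cannot
all lie in $\cU$, as they would give a cycle. Applied to $(S,T^c,2^\Sigma)$ with
$S\subseteq T$, this shows that $\cU$ is closed upwards. Applied to $(S,T,(S\cap T)^c)$, it
shows that $\cU$ is closed under intersections. So $\cU$ is an ultrafilter on a finite set,
and is principal, at $\xi^*$ say. Thus the colour always agrees with the order of the two
blocks at~$\xi^*$, or always disagrees with it.

Choose $\iota$ so that all labels of $B$ lie in $\xi^*$, or all lie outside it. No line is
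then active for $\xi^*$. So $f_{\xi^*}$ can send the points of $B^+$ to successive blocks of
$I_{\xi^*}$, with $x_1,z_1,x_2,z_2,\dots,x_k$ in this order in the first case, and in the
reverse order in the second. For $\xi\ne\xi^*$, embed $W_{\iota^{-1}(\xi)}(B)$ as above using
the first $2m$ elements of $I_\xi$, and send the $z_j$ to later disjoint blocks. For this
$\theta$ we get $\tilde\theta(x_i)<\tilde\theta(z_i)<\tilde\theta(x_{i+1})$ for all $i<k$, as
required.
\end{proof}

\appendix
\section{Ramsey systems without short cycles}

We prove Theorem~\ref{t:ramsey} by running the partite construction of Ne\v set\v ril and
R\"odl~\cite{NR} inside the coset graph of a nilpotent group. Finite groups whose coset
systems have no short cycles were constructed by Januszkiewicz and
\'Swi\c atkowski~\cite{JS} and by Otto~\cite{Ot}. We need a version that admits polynomial
families of homomorphisms. We obtain it from Chen's iterated integrals, indexed by trees as in
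the graph coalgebras of Sinha and Walter~\cite{SW}.

Fix a finite set $X$ and $N\ge4$. An \emph{alphabet} is a countable set $\Lambda$ of letters,
each of which \emph{touches} some subset of~$X$. Let $\gamma$ be a piecewise linear path,
starting at 0, in the space $\R^{(\Lambda)}$ of finitely supported vectors. Let $T$ be a finite
oriented graph without undirected cycles, with a letter $\ell(v)$ at each node. Define
\[
 T(\gamma)=\int\prod_{v\in T}\gamma'_{\ell(v)}(s_v)\,ds_v,
\]
integrated over the times satisfying $s_u<s_v$ for each arc $u\to v$. Then $T(\gamma)$ is the
product of the values of the components of~$T$. For a concatenation of paths,
\begin{equation}\label{e:chen}
 T(\gamma_1\dotsm\gamma_m)=\sum_f\prod_{j=1}^mT[f^{-1}(j)](\gamma_j),
\end{equation}
summed over the maps $f\colon T\to\{1,\dots,m\}$ that weakly increase along arcs; here $T[S]$
is the induced subgraph. If $T^a$ is obtained by reversing the arc $a$, then
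\begin{equation}\label{e:reverse}
 T(\gamma)+T^a(\gamma)=(T-a)(\gamma).
\end{equation}

Call a tree \emph{admissible} if, for every $j$, each subtree whose letters touch $j$ elements
of $X$ in all has at most $N^j$ nodes. Identify two paths if they agree on all admissible
trees. By \eqref{e:chen} this respects concatenation. A segment followed by its reverse has
value 0 on every tree, so we obtain a group $\Gamma=\Gamma(\Lambda)$. The endpoint $\bar g$ of
$g\in\Gamma$ is well defined.

For $u\in X$, deleting the coordinates that touch $u$ gives a retraction $\pi_u$ of $\Gamma$
onto a subgroup~$\Gamma_u$. These retractions commute. The \emph{coset graph} has vertices
$(u,g\Gamma_u)$, and we call $u$ the \emph{part} of such a vertex. Two distinct vertices are
adjacent if their cosets meet; they then lie in different parts.

\begin{lemma}\label{l:holes}
 The coset graph has no induced cycle of length\/ $n$ with\/ $4\le n\le N$.
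\end{lemma}
\begin{proof}
Suppose it has one, with parts $u_1,\dots,u_n$, indices being taken mod~$n$. Choose $g_i$ in the
$i$th and $(i+1)$st cosets, and put $h_i=g_{i-1}^{-1}g_i\in\Gamma_{u_i}$. Then
$h_1\dotsm h_n=1$. As the cycle is induced, $h_i\notin\Gamma_{u_{i-1}}\Gamma_{u_{i+1}}$. Write
$h_i=b_ih_i'c_i$, where $b_i=\pi_{u_{i-1}}(h_i)$ and $c_i=\pi_{u_{i+1}}(b_i^{-1}h_i)$. Then
$h_i'$ is a non-trivial element of $\Gamma_{u_i}$ killed by both $\pi_{u_{i-1}}$ and
$\pi_{u_{i+1}}$, and
\begin{equation}\label{e:word}
 h_1'k_1h_2'k_2\dotsm h_n'k_n=1,\qquad
 k_i=c_ib_{i+1}\in\Gamma_{u_i}\cap\Gamma_{u_{i+1}}.
\end{equation}

Let $T_i$ be a smallest admissible tree with $T_i(h_i')\ne0$. No node of $T_i$ touches~$u_i$,
some node $p_i$ touches $u_{i-1}$, and some node $q_i$ touches~$u_{i+1}$. By \eqref{e:reverse}
and minimality, reversing an arc only changes the sign of $T_i(h_i')$. So we may assume that the
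path from $p_i$ to $q_i$, which may be trivial, is directed. Join $T_1,\dots,T_n$ into a tree
$T$ by arcs $q_i\to p_{i+1}$, $i<n$.

This tree is admissible. Indeed, suppose a subtree $S$ touches $j$ elements and meets more than
one~$T_i$. Whenever it meets $T_i$ it contains $q_{i-1}$ or $p_{i+1}$, so it touches $u_i$, while
$S\cap T_i$ does not. Hence $|S|\le nN^{j-1}\le N^j$.

Evaluate $T$ on \eqref{e:word} using \eqref{e:chen}, giving $h_i'$ the position $i$ and $k_i$
the position $i+\frac12$. In a non-zero term, no node touching $u_i$ has its position in
$[i-\frac12,i+\frac12]$, and $q_n$ is not at $n+\frac12$. Also
$f(p_1)\le f(q_1)\le f(p_2)\le\dots\le f(q_n)$. Induction from the left gives $f(p_i)\ge i$, and
induction from the right gives $f(q_i)\le i$. So $f(p_i)=f(q_i)=i$ for all~$i$. The component of
$f^{-1}(i)$ containing $p_i$ is thus a subtree of~$T_i$, and by minimality it is all of~$T_i$. The
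value of $T$ is therefore $\prod_iT_i(h_i')\ne0$, contradicting~\eqref{e:word}.
\end{proof}

Next we need a nilpotent Hales--Jewett theorem. The proof combines the induction of Bergelson and
Leibman~\cite{BL} with colour focusing, as in Walters~\cite{Wa}; see also~\cite{JR}. We include it
because we need control of the endpoints.

Consider an alphabet of the form $\Lambda\times\N$, and write $\bar x_i\in\R^{(\Lambda)}$ for the
$i$th component of an endpoint. Call $p\colon\R^{(\N)}\to\Gamma$ \emph{polynomial} if $T\circ p$ is
a polynomial of degree at most $|T|$ for every admissible~$T$. By \eqref{e:chen}, these maps form a
group, which contains the constants and is invariant under shifts of the argument. Let $\cG$ be the
subgroup given by $p(0)=1$. A \emph{derivative} of $p\in\cG$ is a map
\[
 p'(z)=x\,p(z+\beta)\,p(\beta)^{-1}x^{-1},\qquad x\in\Gamma,\ \beta\in\R^{(\N)}.
\]

For $0\le j\le s$, consider those $p\in\cG$ for which $T\circ p$ vanishes when $|T|<s$ and has degree
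at most $j$ when $|T|=s$. By \eqref{e:chen}, a tree of size $s$ is additive and invariant under
conjugation on the normal subgroup of $\Gamma$ where all smaller trees vanish. So these sets are
normal subgroups of~$\cG$, and on them $T(p'(z))=T(p(z+\beta))-T(p(\beta))$ for $|T|=s$. As
admissible trees have bounded size, they form a finite chain
$\cG=\cG_k\supseteq\dots\supseteq\cG_0=\{1\}$, and
\begin{equation}\label{e:derivative}
 p\in\cG_i\quad\Longrightarrow\quad p'\in p\,\cG_{i-1}\qquad(i\ge1).
\end{equation}

Let $\cP\subseteq\cG$ be finite and non-empty. Suppose that each $p\in\cP$ satisfies
$\overline{p(z)}_i=z_ie_p$ for some vector $e_p$, and put $E=\{e_p:p\in\cP\}$. We identify finite
subsets of $\N$ with their indicator vectors. A \emph{$\cP$-line} on a finite interval
$U\subset\N$ is a pair $(x,\alpha)$, with $x\in\Gamma$ and $\emptyset\ne\alpha\subseteq U$, such that
$\bar x_i\in E$ for $i\in U\setminus\alpha$ and $\bar x_i=0$ for all other~$i$. Its \emph{elements}
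are the $xp(\alpha)$, $p\in\cP$.

\begin{lemma}\label{l:HJ}
 For all\/ $r$ and\/ $m$ there is a finite family of $\cP$-lines on an interval\/ $(m,n]$ such that
 every $r$-colouring of\/ $\Gamma$ makes one of them monochromatic.
\end{lemma}
\begin{proof}
If the result holds for $q^{-1}\cP$, where $q\in\cP$, then it holds for~$\cP$. Indeed, replace each
$(x,\alpha)$ by $(yxq(\alpha)^{-1},\alpha)$, where $y$ is fixed with $\bar y_i=e_q$ on $(m,n]$ and
$\bar y_i=0$ elsewhere. So we may assume $1\in\cP$.

Let $w_i$ be the number of non-trivial cosets of $\cG_{i-1}$ in $\cG_i$ that meet~$\cP$. We use
induction on $(w_k,\dots,w_1)$ in the lexicographic order, the case $\cP=\{1\}$ being trivial. Let $j$
be least with $w_j>0$, and fix $q\in\cP\cap\cG_j$ with $q\ne1$. Suppose $\cP'$ consists of the members
of $\cP\setminus\{1\}$ and finitely many of their derivatives. By \eqref{e:derivative}, $q^{-1}\cP'$ has
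the same $w_i$ as $\cP$ for $i>j$, and a smaller~$w_j$. So the result holds for every such~$\cP'$. Note
that $e_{p'}=e_p$.

An \emph{$s$-fan} on $U$ is a tuple $(x;\alpha_1,\dots,\alpha_s)$ such that $\bar x_i\in E$ on $U$,
$\bar x_i=0$ elsewhere, and each $(x,\alpha_j)$ is a $\cP$-line. It is \emph{polychromatic} if the $s+1$
sets $\{x\}$ and $\{xp(\alpha_j):p\ne1\}$ are monochromatic in distinct colours. We claim that for each
$s$ there is a finite family of $\cP$-lines and $s$-fans, on an interval $(m,n_s]$, such that every
$r$-colouring makes one of the lines monochromatic or one of the fans polychromatic. For $s=0$ take
$x=1$. The case $s=r$ is the lemma.

Given the family for $s$, let $\Phi$ be the finite set of all elements of its lines and fans. Let $\cP'$
consist of $\cP\setminus\{1\}$ and its derivatives with parameters $x$ and
$\beta\in\{\emptyset,\alpha_1,\dots,\alpha_s\}$, for each fan in the family. Colour $y\in\Gamma$ by the
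pattern of colours on $y\Phi$. In a fixed finite family of $\cP'$-lines on $(n_s,n_{s+1}]$ we find
$(y,\alpha)$ such that all the sets $yp'(\alpha)\Phi$, $p'\in\cP'$, have the same pattern.

If this pattern makes a line $(x,\beta)$ monochromatic, then $(yq(\alpha)x,\beta)$ is a monochromatic
$\cP$-line. Otherwise it makes a fan $(x;\alpha_1,\dots,\alpha_s)$ polychromatic. Consider the fan
$(yx;\alpha,\alpha\cup\alpha_1,\dots,\alpha\cup\alpha_s)$. For $p\ne1$,
\[
 yx\,p(\alpha\cup\beta)=yp'(\alpha)\cdot xp(\beta),
\]
where $p'$ is the derivative with parameters $x$ and~$\beta$. So the $s+1$ sets
$\{yxp(\alpha\cup\beta):p\ne1\}$ are monochromatic in distinct colours. Either $yx$ has one of these
colours, giving a monochromatic line, or the new fan is polychromatic. Only finitely many lines and fans
can arise, so the claim follows.
\end{proof}

\begin{lemma}\label{l:lift}
 Let\/ $\Delta$ be a non-empty family of subsets of\/ $X$, closed under taking subsets, and let\/
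 $r\ge1$. There are a finite graph\/ $H$ and a map\/ $\tau\colon V(H)\to X$ such that
 \begin{enumerate}
  \item $H$ has no induced cycle of length between\/ $4$ and\/~$N$;
  \item $\tau$ maps each clique bijectively onto a member of\/~$\Delta$;
  \item for every $r$-colouring of the cliques there is an $r$-colouring\/ $\chi$ of\/ $\Delta$ such
   that each\/ $D\in\Delta$ is the image of a clique whose subcliques\/ $\kappa$ all have colour\/
   $\chi(\tau\kappa)$.
 \end{enumerate}
\end{lemma}
\begin{proof}
A \emph{picture} over $\Lambda$ is a finite set $\Pi\subseteq\Gamma(\Lambda)\times\Delta$. Write
$[g]_I=\{(u,g\Gamma_u):u\in I\}$. Let $H(\Pi)$ be the subgraph of the coset graph induced by the union of
the cliques $[g]_D$, $(g,D)\in\Pi$, and let $\tau$ give the part. It satisfies (i) by
Lemma~\ref{l:holes}.

A vertex $(u,g\Gamma_u)$ determines the coordinates of $\bar g$ that touch~$u$. Call two vertices
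\emph{compatible} if they lie in different parts and agree on all coordinates that both determine. Call
$\Pi$ \emph{proper} if the parts of any pairwise compatible vertices of $H(\Pi)$ form a member
of~$\Delta$. Adjacent vertices are compatible, so this implies~(ii). We start with one letter, touching
all of~$X$, and the proper picture $\{(g_D,D):D\in\Delta\}$, where the endpoints $\bar g_D$ are distinct.

Suppose we have a proper picture $\Pi$ over $\Lambda$, and $I\in\Delta$. Add a letter $t$ touching
$X\setminus I$, and pass to the alphabet $(\Lambda\cup\{t\})\times\N$, in which $(\ell,i)$ touches the same
set as~$\ell$. The linear map $e_\ell\mapsto\sum_iz_ie_{(\ell,i)}$ on basis vectors induces a homomorphism
$g\mapsto g^z$, which maps each $\Gamma_u$ into the new~$\Gamma_u$. Let $t_z$ be the segment from 0 to
$\sum_iz_ie_{(t,i)}$. Apply Lemma~\ref{l:HJ}, with $m=0$, to the polynomial maps
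\[
 p_g(z)=t_zg^zt_z^{-1},\qquad(g,D)\in\Pi,\ D\supseteq I.
\]
Let $\Pi'$ consist of all pairs $(xt_\alpha g^\alpha,D)$, where $(x,\alpha)$ is one of the resulting lines
and $(g,D)\in\Pi$.

To see that $\Pi'$ is proper, take pairwise compatible vertices. Those with parts outside $I$ determine the
$t$-coordinates, so they all arise from the same~$\alpha$. Choose $i$ in this set, or take $i=1$ if there
are no such vertices. For a vertex arising from $(x,\alpha')$ and $(g,D)$, the $\Lambda$-coordinates in
component $i$ are those of $\bar g$ if $i\in\alpha'$. Otherwise its part is in~$I$, and they are those of
some $\bar g'$ with $(g',D')\in\Pi$ and $D'\supseteq I$. In either case they match a vertex of $H(\Pi)$ in the
same part. These vertices of $H(\Pi)$ are pairwise compatible, so their parts form a member of~$\Delta$.

Each map $g\mapsto xt_\alpha g^\alpha$ sends $\Pi$ into $\Pi'$ and induces a part-preserving homomorphism
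$H(\Pi)\to H(\Pi')$. As $t_\alpha\in\Gamma_u$ for $u\in I$, we have
$[xt_\alpha g^\alpha]_I=[xp_g(\alpha)]_I$. Given a colouring of the cliques of $H(\Pi')$, colour each group
element $y$ by the colour of $[y]_I$, or arbitrarily if that is undefined. By Lemma~\ref{l:HJ}, one of our
maps sends all the cliques $[g]_I$, with $(g,D)\in\Pi$ and $D\supseteq I$, to cliques of one colour.

Perform this step once for each $I\in\Delta$, and let $H$ be the last graph. Given a colouring, pull it back
through the steps in reverse order. The images of the original cliques $[g_D]_D$ satisfy~(iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ramsey}]
The finite ordered structures in a language with relations and partial functions form a Ramsey class
\cite{HN,EHN2}. So there is a finite ordered structure $Q$ such that, for every $r$-colouring of its
substructures, some substructure $P'\cong P$ has the same colour on any two isomorphic substructures.

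Let $X$ be the set of substructures of~$Q$. For $S\subseteq Q$ put
\[
 \supp S=\{R\in X:S\not\subseteq R\}.
\]
Let $\Delta$ consist of the subsets of the sets $\supp P'$, where $P'\in X$ and $P'\cong P$. Take $H$ from
Lemma~\ref{l:lift}, with $\max(4,N|X|)$ in place of~$N$. Let $Z$ be the set of pairs $(x,\kappa')$, where
$x\in Q$ and $\kappa'$ is a clique with $\tau\kappa'=\supp\{x\}$. Order $Z$ by $x$, breaking ties
arbitrarily. For each clique $\kappa$ define a bag
\[
 B(\kappa)=\{(x,\kappa')\in Z:\kappa'\subseteq\kappa\}.
\]
It projects bijectively onto the intersection of all $R\in X\setminus\tau\kappa$. This is a substructure of a
copy $P'$ of~$P$, because $P'\notin\supp P'$, and we pull back its structure. Since
$B(\kappa_1)\cap B(\kappa_2)=B(\kappa_1\cap\kappa_2)$, we obtain a $P$-system.

Given $N$ elements of $Z$, let $U$ be the union of their cliques. Then $H[U]$ is chordal, so its maximal cliques
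can be listed as $\kappa_1,\dots,\kappa_m$ in such a way that each, after the first, meets the union of its
predecessors inside one of them. The union $F$ of the bags $B(\kappa_i)$ contains the given elements, and
$B(\kappa)\cap F=B(\kappa\cap U)$ for every clique~$\kappa$. So $F$ is a forest, which proves~(i).

For (ii), colour each clique $\kappa$ by the colour of $B(\kappa)$, and take $\chi$ from
Lemma~\ref{l:lift}(iii). Colour each substructure $S$ of $Q$ by $\chi(\supp S)$, or arbitrarily if
$\supp S\notin\Delta$, and choose $P'$ as above. Let $\kappa$ be the clique that Lemma~\ref{l:lift}(iii) provides
over $\supp P'$. Then $B(\kappa)\cong P'$. Its substructure over $S\subseteq P'$ is the bag of the subclique over
$\supp S$, and so has colour $\chi(\supp S)$.
\end{proof}

\end{document}
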